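\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Moduli of Calabi-Yau fourfolds fibred by surfaces]{A sharp bound for the moduli of Calabi-Yau fourfolds fibred by K3 or abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Calabi-Yau fourfold fibred by K3 or abelian surfaces satisfies $h^{3,1}\le 303148$. No condition is placed on the polarisation of the fibres, the singular fibres or the base. The bound is attained, and every fourfold that comes close to it deforms to a birational model of a hypersurface of degree $3612$ in $\PP(1,1,84,516,1204,1806)$.
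\end{abstract}
\maketitle

\section{Introduction}

This paper determines the largest number of moduli that a Calabi-Yau fourfold fibred by surfaces can have.

One approach to classifying Calabi-Yau manifolds is to write down models for their fibrations. Thompson \cite{Th} recovers the relative log canonical model of a threefold fibred by K3 surfaces of degree two from bundles and sections on the base. Such a model lets one count parameters, but it depends on the polarisation and on assumptions about the singular fibres.

In dimension four the largest known count is $h^{3,1}=303148$. It comes from a K3-fibred weighted hypersurface \cite{KLRY}, which is expected to be extremal; see \cite{TW,ETW}. There are boundedness theorems for fibred Calabi-Yau varieties \cite{EFGMS,FX}, and Xu \cite{Xu} has announced uniform bounds for Betti numbers in dimension at most four. To our knowledge, none of these determines the optimal constant. For explicit estimates on elliptic threefolds, see \cite{Ta,BL}.

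Here we replace the coefficients of an equation by modular forms, which are available for every polarisation. Evaluated on the volume form of the fourfold, they give pluri-anticanonical forms on the base. We count deformations of these forms by restricting to rational curves, that is, to K3-fibred threefolds. The main point is a bend-and-break estimate. Suppose that such a threefold has $\delta$ nodal fibres, and that the transcendental lattice of its very general fibre has rank $r$. Then a nontrivial deformation that keeps the worse singular fibres in place can fix at most $\delta/r$ very general fibres together with their $2$-forms. The Borcherds form controls both $\delta$ and the number of worse fibres.

The outcome is the following (Theorem \ref{main}).

\begin{thm}
Let $X$ be a Calabi-Yau fourfold that admits a fibration by surfaces. Then $h^{3,1}(X)\le 303148$, and this bound is attained. If $h^{3,1}(X)>301000$, then a very general small deformation of $X$ is birational to a hypersurface of degree $3612$ in $\PP(1,1,84,516,1204,1806)$.
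\end{thm}

Several ideas are borrowed. The use of quasi-pullbacks of the Borcherds form on families of K3 surfaces is due to Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}. Choosing a vector of $E_8$ to control the weight follows Gritsenko, Hulek and Sankaran \cite{GHS}. Proposition \ref{bend} adapts Mori's bend-and-break to period maps. The extremal case rests on the ring of modular forms computed by Hashimoto and Ueda \cite{HU}.

\medskip
\noindent\emph{Notation.} We work over $\C$. Root lattices are negative definite, a root is a vector of square $-2$, and $U$ is the hyperbolic plane. We write $x_+=\max(x,0)$.

\section{The Period Data of a Fourfold Fibred by Surfaces}\label{data}

\begin{defn}
A \emph{Calabi-Yau fourfold} is a smooth, simply connected, projective fourfold $X$ with $\omega_X\cong\cO_X$ and $H^2(X,\cO_X)=0$. A \emph{fibration by surfaces} is a surjective morphism $f\colon X\to B$ with connected fibres onto a normal projective surface.
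\end{defn}

By adjunction the general fibre is a K3 or abelian surface. The deformation space of $X$ is smooth of dimension $h:=h^{3,1}(X)$. We first check that the fibration deforms (compare \cite{Ko,B+}).

\begin{lemma}
Every small deformation of $X$ admits a fibration by surfaces.
\end{lemma}

\begin{proof}
Let $D$ be the pull-back of a general very ample divisor on $B$. The universal divisor over $|D|$ is a projective bundle over $X$, so it has $h^{2,0}=0$. By the global invariant cycle theorem, the monodromy invariant part of $H^2(D)$ has type $(1,1)$. By duality and semisimplicity, that of $H^4(D)$ has type $(2,2)$. Hence $H^{3,1}(X)\to H^{3,1}(D)$ is zero.

This is the map $H^1(T_X)\to H^1(N_{D/X})$, so $H^1(T_X(-\log D))\to H^1(T_X)$ is onto. Deformations of a Calabi-Yau manifold together with a smooth divisor are unobstructed \cite{Ia}. Thus $D$ extends over the deformation space of $X$. Applying this to three members with no common point, we see that $\cO(D)$ stays globally generated. Its numerical dimension remains two.
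\end{proof}

Choose an algebraic family $(X_s)_{s\in M}$ of deformations of $X$, with $M$ smooth and irreducible of dimension $h$ and with bijective Kodaira-Spencer maps. We freely replace $M$ by an \'etale cover of a dense open set. In this way the fibrations, the volume forms $\Omega_s$ and all birational constructions below can be chosen in families. From now on $X=X_s$ is a very general member.

Let $T$ be the transcendental lattice of a very general fibre of $f$, and put $r=\rk T\le 21$. Over a dense open subset of the family of bases, $T$ defines a variation of Hodge structure. Its Hodge bundles $L=F^2\subset F^1$ have ranks $1$ and $r-1$. Let $m$ be the largest integer with $\varphi(m)\le r$, where $\varphi$ is Euler's function. Then
\begin{equation}\label{m}
m\le 30\ \text{ if } r\le 11,\qquad m\le 42\ \text{ if } r\le 15,\qquad m\le 66\ \text{ always}.
\end{equation}

Let $\cD$ be a component of $\{\omega\in T\otimes\C:\omega^2=0,\ \omega\cdot\bar\omega>0\}$, and let $\Gamma\subset \mathrm O(T)$ be its stabiliser. A modular form of weight $j$ is a $\Gamma$-invariant holomorphic function on $\cD$ that is homogeneous of degree $-j$ and holomorphic at the cusps. Fix a sufficiently divisible weight $w\ge2$, so that the space $R_w$ of such forms embeds the Baily-Borel compactification.

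We use the following standard consequences of \cite{Sc,Mu}; see also \cite{Fu}. Suppose that a variation of this type is given on the complement of a simple normal crossing divisor in a smooth variety, and let $\omega\ne0$ be a rational section of $L$. Near a general point of a prime divisor $P=\{t=0\}$,
\[
\omega\cdot\bar\omega\asymp |t|^{-2c(P)}\bigl|\log|t|\bigr|^a,\qquad c(P)\in\Q,\quad a\in\{0,1,2\}.
\]
\begin{itemize}
\item[(P1)] The number $e^{2\pi i c(P)}$ is an eigenvalue of the local monodromy. So the denominator of $c(P)$ is at most $m$.
\item[(P2)] The rational functions $I(\omega)$, $I\in R_w$, generate $\cO(-w\sum c(P)P)$. A form of weight $j$, for any arithmetic group containing the monodromy, has order at least $jc(P)$ along $P$.
\end{itemize}

On a smooth model of $B$ write $\Omega=\eta\otimes\omega$, where $\eta$ is a local generator of the canonical bundle. This defines $c(P)$ for every divisor $P$ over $B$. A modular form $I$ of weight $j$ gives a rational section $I(\Omega):=I(\omega)\eta^{-j}$ of $-jK$, independent of $\eta$. Up to a constant,
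\begin{equation}\label{vol}
\int_X|\Omega|^2=\int_B(\omega\cdot\bar\omega)\,|\eta|^2 .
\end{equation}
This is finite, so $c(P)<1$ for all $P$. If $P$ is a divisor on $B$ itself, inserting a power of $|t|$ in the integrals shows that $1-c(P)$ is the log canonical threshold of $f^*P$ over the generic point of $P$. In particular $c(P)\ge0$ in that case.

\begin{lemma}\label{torelli}
The forms $I(\lambda\Omega_s)$, $I\in R_w$, cannot be constant along a curve in $M\times\C^*$, even up to birational maps of the base.
\end{lemma}

\begin{proof}
These forms determine $\omega$ up to $\Gamma$ and a root of unity, so they determine \eqref{vol}. But $-\log\int|\Omega_s|^2$ is a potential for the Weil-Petersson metric, which is positive definite on $M$. So $s$ is constant on such a curve. Then $|\lambda|$, and hence $\lambda$, is constant too.
\end{proof}

\subsection{A Model for the Base}

We will count sections on a simple rational model of $B$.

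\begin{lemma}\label{base}
There is a surface $Y$ birational to $B$, equal to $\PP^2$ or to a Hirzebruch surface $\FF_e$ with $e\le 2m$, and a reduced curve $\Sigma_0\subset Y$, such that:
\begin{enumerate}
\item[(i)] $c(P)\ge0$ for every prime divisor $P$ on $Y$;
\item[(ii)] if $c(P)=0$ and $P\not\subset\Sigma_0$, then $P$ is a divisor on $B$;
\item[(iii)] as $s$ varies, $\Sigma_0$ moves in a family of dimension at most $16$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $B$ is klt \cite{Am}. By \cite[Theorem 3]{KL}, $X$ dominates no non-uniruled curve or surface, so $B$ is rational. Resolve minimally the points of $B$ that are not Du Val. The exceptional curves have negative discrepancy. The pull-backs of the regular forms $I(\Omega)$ therefore vanish on them, so these curves have $c>0$.

Now run the minimal model programme. It ends with a Du Val surface $B'$ that is either a del Pezzo surface or a Mori fibre space over $\PP^1$. Let $\tilde B$ be its minimal resolution. Contract $\tilde B$ to $Y=\PP^2$ or $\FF_e$, working over $\PP^1$ in the second case. The forms $I(\Omega)$ stay regular at each step, which gives (i). Let $\Sigma_0$ consist of the exceptional curves of $\tilde B\to B'$ that survive on $Y$. Then (ii) holds.

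In the del Pezzo case $\tilde B$ is a blow-up of $Y$ in at most eight points, which gives (iii). In the other case $\Sigma_0$ is a union of fibres, lying over the multiple fibres of $B'\to\PP^1$. For general $I\in R_w$ the pair $(B',\frac1w\operatorname{div}I(\Omega))$ is klt, with numerically trivial log canonical class. By the canonical bundle formula \cite{Am}, its discriminant on $\PP^1$ has degree at most $2$. Each multiple fibre contributes at least $\frac12$, so there are at most four.

Finally let $\sigma\subset\FF_e$ be the negative section, with $e>2$. Every section of $-wK_Y$ vanishes to order at least $w(1-2/e)$ on $\sigma$. Hence $1-2/e\le c(\sigma)\le 1-1/m$.
\end{proof}

Let $|C|$ be the system of lines on $\PP^2$, of curves of bidegree $(1,1)$ on $\FF_0$, or of sections of square $e$ on $\FF_e$ when $e\ge1$. It is free, and its general member is a smooth rational curve. Put
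\[
n=C^2,\qquad d=-K_Y\cdot C=n+2,\qquad v=\frac{d^2}{2n}.
\]
Then $1\le n\le 2m$, so $v\le (m+1)^2/m$. Summing an arithmetic progression gives, for real $x\ge0$,
\begin{equation}\label{sum}
\sum_{j\ge0}(xd+1-jn)_+\le\frac{(xd+1+n/2)^2}{2n}=\bigl(x+\tfrac12\bigr)^2v .
\end{equation}
Filtering sections by their order of vanishing along $C$, we deduce
\begin{equation}\label{h0}
h^0(Y,D)\le\bigl(x+\tfrac12\bigr)^2v\qquad\text{if } D\cdot C\le xd .
\end{equation}

\section{Structure of the Singular Fibres}\label{fibres}

Throughout this section we assume that $r\ge12$ and $T\not\cong U^2\oplus E_8$. The fibres are then K3 surfaces. Let $\Lambda$ be the K3 lattice, $N=T^\perp$ the Picard lattice of a very general fibre, and $G\subset\mathrm O(\Lambda)$ the monodromy group. The group $G$ fixes an ample class $H$, but it may act nontrivially on $N$. We let it act on $\Lambda\oplus E_8$, trivially on the second factor.

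\begin{lemma}\label{lattice}
There is a decomposition $N\oplus E_8=U\oplus K$ such that $G$ fixes $U$ pointwise and the number $\nu$ of roots of $K$ satisfies $0<\nu\le370$. If $r\ge16$, then $\nu\le264$.
\end{lemma}

\begin{proof}
Write $H^2-1=a_1^2+\dots+a_4^2$. In the usual coordinates on $E_8$ put
\[
u_1=(1,a_1,a_2,a_3,a_4,0,0,0),\qquad u_2=(1,0,0,0,0,1,0,0).
\]
Then $H+u_1$ and $u_2$ span a pointwise fixed copy of $U$. Its complement $K$ is negative definite of rank $28-r\le16$, and contains the root $(0,\dots,0,1,1)$.

A simply laced root system of rank at most $12$ has at most $264$ roots. One of rank at most $16$ with more than $370$ roots is $E_8^2$, or has a component $D_{15}$ or $D_{16}$. The first case would make $T$ unimodular of rank $12$, which we have excluded.

In the other cases $G$ acts on that component by signed permutations of the coordinate vectors $\epsilon_i$. No root of $K$ is orthogonal to all $G$-invariant vectors, since it would be a root of $N$ orthogonal to $H$. So no element of $G$ sends $\epsilon_i$ to $\pm\epsilon_j$ with $j\ne i$, and at most one $\epsilon_i$ has its sign changed. Thus $G$ fixes a copy of $U\oplus D_{14}\cong U\oplus E_8\oplus D_6$ pointwise.

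Using the new hyperbolic plane, we may replace $K$ by $E_8\oplus K_1$ with $\rk K_1\le8$. As before $K_1\not\cong E_8$, so $K_1$ has at most $128$ roots and $\nu\le368$.
\end{proof}

The complement of $U$ in $\Lambda\oplus E_8$ is the even unimodular lattice $II_{2,26}$, in which $T$ and $K$ are orthogonal complements. The Borcherds form $\Phi_{12}$ for this lattice has weight $12$ and character $\det$. Its divisor is the sum of the root hyperplanes \cite{Bo}. Its quasi-pullback
\[
\Phi(\omega)=\frac{\Phi_{12}(z)}{\prod_{\alpha}(\alpha\cdot z)}\bigg|_{z=\omega\in\cD},
\]
where $\alpha$ runs over the positive roots of $K$, is holomorphic of weight $k=12+\nu/2$ \cite{BKPS}. Its square is invariant under an arithmetic group containing the monodromy. It does not vanish at the period of a very general fibre, as that period is orthogonal to no nonzero vector of $T$.

So $\Phi^2(\Omega)$ is a nonzero section of $-2kK_Y$. Let $2o(P)$ be its order along $P$. Then
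\begin{equation}\label{budget}
o(P)\in\tfrac12\Z,\qquad o(P)\ge kc(P)\ge0,\qquad \sum_P o(P)\,P\cdot C=kd .
\end{equation}

\begin{defn}
A prime divisor $P\not\subset\Sigma_0$ on $Y$ is \emph{mild} if $c(P)=0$ and the fibre of $f$ over its general point has at worst Du Val singularities. We then write $\mu(P)$ for the total Milnor number of that fibre. Let $\Sigma_1$ be the union of the prime divisors outside $\Sigma_0$ that are not mild, and put $\delta=\sum_{P\text{ mild}}\mu(P)\,P\cdot C$.
\end{defn}

\begin{prop}\label{local}
Put $\kappa=72$ if $r\le15$, and $\kappa=66$ if $r\ge16$. If $P$ is mild, then $o(P)\ge\mu(P)/2$. If $P\subset\Sigma_1$, then $o(P)\ge k/\kappa$.
\end{prop}

\begin{proof}
If $c(P)>0$, then $o(P)\ge k/m$ and we are done. So assume that $c(P)=0$, and restrict $f$ to a general disc transverse to $P$, with coordinate $t$. By Lemma \ref{base}(ii) we get a smooth threefold on which $\omega$ generates the relative canonical bundle. Its central fibre $X_0$ is reduced and semi-log canonical.

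\emph{Du Val fibres.} The local monodromy is the product of the Coxeter elements of the singular points, and fixes no nonzero vector in the span of the vanishing roots. These roots are therefore orthogonal to $U$ and to $H$. So they lie in $II_{2,26}$ but not in $K$.

A singular point with Milnor number $\mu_i$ and Coxeter number $h_i$ has $\mu_ih_i/2$ positive vanishing roots $\alpha$. By quasi-homogeneity each satisfies $\alpha\cdot\omega=O(|t|^{1/h_i})$. Near the limiting period $\Phi$ is divisible by the product of these linear forms. Hence $o(P)\ge\sum\mu_i/2$.

\emph{The Kulikov model.} Now suppose that $X_0$ has a worse singularity. By the classification of semi-log canonical hypersurface singularities \cite{LR}, such a point is simple elliptic, a double normal crossing point, a pinch point, or has equation
\begin{equation}\label{cusp}
x_1x_2x_3+x_1^{p_1}+x_2^{p_2}+x_3^{p_3}=0,\qquad \theta:=1-\textstyle\sum 1/p_i>0 .
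\end{equation}
Here $2\le p_i\le\infty$, terms with $p_i=\infty$ are omitted, and necessarily $\theta\ge1/42$.

Make a base change $t=\tau^q$ with $q$ large and divisible, so that a Kulikov model exists. The pulled back threefold is canonical and crepant birational to it. So each crepant divisor over $\tau=0$ is a component of the Kulikov fibre. We count such divisors.

At a point \eqref{cusp}, give $(x_1,x_2,x_3,\tau)$ positive integer weights $(a_1,a_2,a_3,1)$. Suppose that $\sum a_i$ equals one of $q,p_1a_1,p_2a_2,p_3a_3$ and is smaller than the other three. Then the initial form of the equation is a reduced binomial, and the weighted blow-up gives a crepant divisor. The number of such weights is
\[
\frac{\theta^2q^2}{2}+\sum_i\frac{\theta q^2}{2p_i}+O(q)=\frac{\theta q^2}{2}+O(q).
\]
So the Kulikov fibre has type III. By Euler's formula it has at least $q^2/42+O(q)$ triple points.

If there is no point \eqref{cusp}, blow up the double curves and make the natural weighted blow-ups of the simple elliptic points. No three log canonical places meet on the result, so the Kulikov fibre is not of type III. A double curve gives at least $q/2$ crepant divisors. A simple elliptic point is quasi-homogeneous of degree $l\in\{3,4,6\}$, and the multiples of its weights give $q/l$ crepant divisors. So the Kulikov fibre has type II, with at least $q/6$ double curves.

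\emph{The Fourier expansion.} By \cite{FS}, the logarithm of the monodromy in $\tau$ is $x\mapsto(x\cdot e)y-(x\cdot y)e$, with $e\in T$ primitive isotropic and $y\in T\cap e^\perp$. In type III, $y^2$ is the number of triple points. In type II, $y$ is the number of double curves times a vector $e'$ that is primitive isotropic modulo $e$.

Use the tube domain coordinate $z\in II_{1,25}\otimes\C$ attached to $e$. Then $z-y\log\tau/2\pi i$ is holomorphic, and $\omega\cdot e$ has a finite nonzero limit because $c(P)=0$. Let $W$ be the reflection group of $II_{1,25}$ and $\rho$ its isotropic Weyl vector, which has product $1$ with every simple root. Choose the chamber to contain $y$. By \cite{Bo},
\[
\Phi_{12}=\sum_{g\in W}\det(g)\,\Delta(g\rho\cdot z),
\]
where $\Delta$ is the elliptic cusp form of weight $12$. Up to a nonzero constant, $\Phi$ is the restriction of $(\prod_\alpha\partial_\alpha)\Phi_{12}$. Differentiating termwise and using $g\rho\cdot y\ge\rho\cdot y$, we get $o(P)\ge\rho\cdot y/q$.

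Let the components of the root system of $K$ have ranks $r_i$ and Coxeter numbers $h_i$, so that $\nu=\sum r_ih_i$. Recall that the Coxeter number of the component containing a given root does not decrease when the root system is enlarged.

In type II, $\rho\cdot e'$ is the Coxeter number of the Niemeier lattice $e'^\perp/e'$ \cite[Chapter 26]{CS}. This lattice contains $K$, so
\[
o(P)\ge\frac{\max h_i}{6}\ge\frac{\nu}{6\rk K}.
\]

In type III, the projection of $\rho$ to $y^\perp$ has squared length $(\rho\cdot y)^2/y^2$. Its further projection to the span of the roots of $y^\perp$ is, up to sign, their Weyl vector. The Weyl vector of an irreducible system of rank $r'$ and Coxeter number $h'$ has squared length $r'h'(h'+1)/12$. Since $K\subset y^\perp$, it follows that
\[
\frac{(\rho\cdot y)^2}{y^2}\ge\frac1{12}\sum r_ih_i^2\ge\frac{\nu^2}{12\rk K}.
\]
Letting $q\to\infty$ gives $o(P)\ge\nu/\sqrt{504\rk K}$.

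In both types $o(P)\ge\nu/96$, and $o(P)\ge\nu/78$ if $r\ge16$. As $\nu>0$ we also have $o(P)\ge\frac12$. Therefore $k/o(P)=(12+\nu/2)/o(P)$ is at most $24+48$, and at most $24+39$ if $r\ge16$.
\end{proof}

Let $x\in[0,1]$ be the fraction of the sum in \eqref{budget} that comes from $\Sigma_1$. The proposition gives
\begin{equation}\label{share}
\Sigma_1\cdot C\le\kappa xd,\qquad \delta\le2k(1-x)d .
\end{equation}

\section{Counting Deformations}\label{count}

In this section $r$ is arbitrary, but we still assume that $T\not\cong U^2\oplus E_8$. We define a subvariety $M'\subset M$ through $s$ and a number $b$ as follows.
\begin{itemize}
\item If $r\le11$, put $M'=M$ and $b=md$.
\item If $r\ge12$, let $M'$ be the locus on which $\Sigma_0$ and $\Sigma_1$ are the same as at $s$, and put $b=\delta/r$.
\end{itemize}
By generic smoothness $M'$ is smooth at $s$. In the second case, Lemma \ref{base}(iii), \eqref{h0} and \eqref{share} give
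\begin{equation}\label{codim}
h-\dim M'\le16+\bigl(\kappa x+\tfrac12\bigr)^2v .
\end{equation}

\begin{prop}\label{bend}
Let $C$ be general in $|C|$. Let $A\subset C$ be a finite set of very general points of $Y$. Let $S\subset M'$ be an irreducible curve through $s$ along which the values $I(\Omega)(p)$, for $I\in R_w$ and $p\in A$, are constant. If the restrictions $I(\Omega)|_C$ are not all constant along $S$, then $|A|\le b$.
\end{prop}

\begin{proof}
The $I(\Omega)|_C$ are binary forms of degree $wd$, whose coefficients are rational functions on the smooth completion $\bar S$. Some coefficient has a pole, say at $0\in\bar S$. Let $\tau$ be a parameter there and put $F=C\times\{0\}$.

After a finite base change, $a=-c(F)$ is a positive integer. The forms $\tau^{aw}I(\Omega)|_C$ are regular along $F$ and do not all vanish on it. Let $\mathfrak a$ be the ideal that they generate. Since $I(\Omega)(p)$ is constant, $\mathfrak a$ vanishes at $(p,0)$ for each $p\in A$.

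Take a log resolution. By (P2), the order of $\mathfrak a|_F$ at $p$ is $w(c(P)+a\operatorname{ord}_P\tau)$, where $P$ is the boundary component meeting the strict transform of $F$ over $p$. This is positive, so by (P1) it is at least $w/m$. Hence $|A|\le md$, which settles the case $r\le11$.

Now let $r\ge12$. We show that the mild points of $C$ that tend to a given $p\in A$ as $\tau\to0$ have total Milnor number at least $r$. This will give $r|A|\le\delta$.

The horizontal curves on $C\times\bar S$ with $c>0$ are constant sections, coming from $\Sigma_0\cup\Sigma_1$, and they miss $(p,0)$. So $(p,0)$ is an isolated zero of $\mathfrak a$. It is therefore a point of indeterminacy of the period map to the Baily-Borel compactification.

On the resolution, the fibre over $(p,0)$ maps onto a connected curve. This curve contains the period point of $(p,s)$, since the period map is constant on $\{p\}\times\bar S$. Choose an exceptional component $E$ whose image is a curve through that point. The Hodge structure $T$ at $(p,s)$ has no nonzero rational $(1,1)$-class. The same then holds at a very general point of $E$, so the Hodge structure there is irreducible.

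Suppose that the total Milnor number is less than $r$. The monodromy $\gamma$ around a mild point satisfies $\rk(\gamma-1)\le\mu$. So, in a small bidisc around $(p,0)$, the vectors invariant under the monodromy of the slices $\tau=\text{const}$ form a nonzero local subsystem $T'$. It is pulled back from the punctured $\tau$-disc.

The monodromy around $E$ has finite order, because $E$ does not map into the boundary. On $T'$ it is a positive power of the monodromy in $\tau$. Hence $T'$ has finite monodromy group. On a finite cover of the surface the variation extends over an open part of a curve above $E$, where it has a nonzero subsystem with finite monodromy. By the theorem of the fixed part \cite{Sc} and irreducibility, the period map is constant on $E$. This is a contradiction.
\end{proof}

Let $V$ be the tangent space of $M'$ at $s$. Regard $\partial\in V$ as a tangent vector to $Y\times M'$ along $Y\times\{s\}$, and put
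\[
\psi(\partial)=\nabla_\partial\omega/\omega .
\]
This is a rational section of $\mathcal Hom(L,F^1)$ on $Y$, independent of $\eta$. It determines the derivatives of the $I(\Omega)$. So $\psi$ is injective, by Lemma \ref{torelli} and generic smoothness.

\begin{lemma}\label{degree}
Let $r\ge12$, and let $C$ and $A$ be as in Proposition \ref{bend}. Let $Z\subset\psi(V)|_C$ be a space of sections that vanish on $A$ and generate a sheaf of rank $\ell$. Then
\[
\dim Z\le\delta/2+\ell(1-|A|).
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the sheaf generated by $Z$ on $C\cong\PP^1$, so that $\dim Z\le\deg\mathcal G+\ell$. Take a finite cover $\pi\colon C'\to C$ on which the local monodromies are unipotent. Let $\mathcal H$ be the canonical extension of $\mathcal Hom(L,F^1)$ to $C'$.

Every subsheaf of $\mathcal H$ has degree at most zero. Indeed, $\mathcal H$ is an extension of $L^{-1}\otimes(F^1/L)$ by $\cO$. If $0\ne\mathcal E\subset F^1/L$, then $\mathcal E\oplus L^{-1}$ is a Higgs subsheaf of the graded Hodge bundle. Semistability \cite{Si} gives $\deg\mathcal E\le\deg L$. Since $\deg L\ge0$, we get $\deg(L^{-1}\otimes\mathcal E)\le0$.

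Next we bound the poles of $\psi(\partial)$. Near a singular point $t=t_0(s)$ of the variation, write $t-t_0(s)=u^q$ on the cover. Then $\omega$ is a power of $u$ times a generator of the canonical extension of $L$. In the coordinates $(u,s)$, differentiation at fixed $t$ is
\[
\partial-\frac{\partial t_0}{qu^{q}}\;u\frac{\partial}{\partial u}.
\]
So $\psi(\partial)$ is regular if $\partial t_0=0$, which is the case on $\Sigma_0\cup\Sigma_1$.

At a mild point the polar parts are all multiples of a single one, whose order is at most $1$ when measured in $t$. If $\mu=1$ the order is at most $\frac12$, since the variation extends smoothly after a double cover. In either case the order is at most $\mu/2$.

Thus $\pi^*(\mathcal G(A))$ lies in a sheaf containing $\mathcal H$ with colength at most $(\deg\pi)\delta/2$. Hence $\deg\mathcal G\le\delta/2-\ell|A|$.
\end{proof}

\begin{prop}\label{general}
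If $T\not\cong U^2\oplus E_8$, then $h<301000$.
\end{prop}

\begin{proof}
Choose curves $C_1,C_2,\ldots$ in $|C|$, and points on them, very generally together with $s$. Let $V_j\subset V$ consist of those $\partial$ for which $\psi(\partial)$ vanishes on $C_1,\dots,C_j$. Put $Z_j=\psi(V_j)|_{C_{j+1}}\cong V_j/V_{j+1}$, and let $\ell_j\le r-1$ be the rank of the sheaf it generates. Elements of $Z_j$ vanish at the $jn$ points where $C_{j+1}$ meets the earlier curves.

Let $A$ consist of these points and some further very general points of $C_{j+1}$. The map $s'\mapsto(\omega(p,s'))_{p\in A}$ has constant rank near $s$. So its fibre through $s$ is smooth, and its tangent space consists of the $\partial$ for which $\psi(\partial)$ vanishes on $A$. Near $s$ this fibre is the algebraic set on which the $I(\Omega)(p)$ are constant.

If a nonzero element of $Z_j$ vanishes on $A$, the fibre therefore contains a curve as in Proposition \ref{bend}, and $|A|\le b$. Each further point imposes at most $\ell_j$ conditions, so
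\begin{equation}\label{first}
\dim Z_j\le\ell_j(b+1-jn)_+ .
\end{equation}
In particular $Z_j=0$ for large $j$. As $C_{j+1}$ is general and $\psi$ is injective, this forces $V_j=0$. So $\dim V=\sum_j\dim Z_j$.

If $r\le11$, then \eqref{m}, \eqref{sum} and \eqref{first} give
\[
h\le10\cdot(30.5)^2\cdot\frac{31^2}{30}<298000 .
\]

Let $r\ge12$. For $j\ge1$ we have $\dim Z_j\le\frac r2(b+1-jn)_+$. This follows from \eqref{first} if $\ell_j\le r/2$, and from Lemma \ref{degree} otherwise. For $j=0$, Lemma \ref{degree} gives the same bound with $r/2$ added. Combining this with \eqref{sum}, \eqref{share} and \eqref{codim}, we obtain
\[
h\le16+\frac r2+v\,Q(x),\qquad
Q(x)=\Bigl(\kappa x+\frac12\Bigr)^2+\frac r2\Bigl(\frac{2k(1-x)}{r}+\frac12\Bigr)^2 .
\]
The function $Q$ is convex, so it suffices to evaluate it at $0$ and $1$. Lemma \ref{lattice} and \eqref{m} give the following upper bounds.
\[
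\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|c|c|c|}\hline
r & k & \kappa & v & Q(0) & Q(1) & h\\ \hline
12\le r\le15 & 197 & 72 & 43^2/42 & 6668 & 5259 & 293600\\
16\le r\le21 & 144 & 66 & 67^2/66 & 2739 & 4425 & 300994\\ \hline
\end{array}
\]
This proves the proposition.
\end{proof}

\section{The Sharp Bound}

One lattice remains, and for it there is an explicit model. A K3 surface with Picard lattice $U\oplus E_8$, together with a nonzero $2$-form $\omega$, can be written uniquely as
\begin{equation}\label{normal}
y^2=x^3+\Bigl(\sum_{i=0}^4a_{28-6i}u^i\Bigr)x+u^7+\sum_{i=0}^5a_{42-6i}u^i,\qquad \omega=\frac{du\wedge dx}{y}.
\end{equation}
The coefficients $a_j$ are modular forms of weight $j$, and they freely generate the ring of modular forms for $U^2\oplus E_8$ \cite{HU}. The set of weights is
\[
J=\{4,10,12,16,18,22,24,28,30,36,42\},
\]
for which $\sum_J j=242$ and $\sum_J j^2=6644$.

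\begin{thm}\label{main}
Let $X$ be a Calabi-Yau fourfold that admits a fibration by surfaces. Then $h^{3,1}(X)\le 303148$, and this bound is attained. If $h^{3,1}(X)>301000$, then a very general small deformation of $X$ is birational to a hypersurface of degree $3612$ in $\PP(1,1,84,516,1204,1806)$.
\end{thm}

\begin{proof}
By Proposition \ref{general} we may assume that $T\cong U^2\oplus E_8$. Then $m=42$ and $n\le84$. Consider the map
\[
M\times\C^*\times\operatorname{Aut}^0(Y)\longrightarrow\bigoplus_{j\in J}H^0(Y,-jK_Y),\qquad (s,\lambda,g)\longmapsto\bigl(g^*a_j(\lambda\Omega_s)\bigr)_j .
\]
We claim that its fibres are finite. By Lemma \ref{torelli}, $s$ and $\lambda$ are constant on any curve in a fibre. Such a curve would therefore give a subgroup $\mathbb G_a$ or $\mathbb G_m$ of $\operatorname{Aut}(Y)$ preserving the finite measure in \eqref{vol}. The iterates of a suitable element move every point towards the fixed locus, which has measure zero. This contradicts Poincar\'e recurrence. Hence
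\[
h\le\sum_{j\in J}h^0(Y,-jK_Y)-\dim\operatorname{Aut}(Y)-1 .
\]

If $n\le83$, then \eqref{h0} gives $h\le\frac{85^2}{166}\sum_J(j+\frac12)^2<300000$.

Otherwise $Y=\FF_{84}$, whose automorphism group has dimension $89$. Here
\[
h^0(Y,-jK_Y)=\sum_{i=0}^{2j}(86j+1-84i)_+ .
\]
This equals $(j+1)(44j+1)$ for $j<42$, and is one larger for $j=42$. Therefore
\[
h\le44\cdot6644+45\cdot242+11+1-89-1=303148 .
\]

By uniqueness, the form \eqref{normal} of the generic fibre is defined over $\C(Y)$. Sections of $-jK_Y$ on $\FF_{84}$ are forms of degree $86j$ on $\PP(1,1,84)$. Giving $u$, $x$, $y$ the degrees $516$, $1204$, $1806$ turns \eqref{normal} into a hypersurface of degree $3612$. This proves the last assertion.

Conversely, a crepant resolution of a general such hypersurface is a Calabi-Yau fourfold with $h^{3,1}=303148$ \cite{KLRY,TW}. To see that the resolution can be chosen K3-fibred, first resolve the projection to $\PP(1,1)$. The ambient space becomes a toric bundle over $\PP^1$ with fibre $\PP(1,42,258,602,903)$. Replace this fibre by a maximal projective crepant toric partial resolution on which the projection to $\PP(1,42)$ is a morphism.

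The new fibre is singular only at torus fixed points lying over the last four coordinate points. The hypersurface misses these, because the corresponding pure powers have constant coefficients. It is therefore smooth by Bertini's theorem, and it maps to $\FF_{84}$ with K3 fibres.
\end{proof}

\begin{remark}
For $T=U^2\oplus E_8$ and general coefficients in \eqref{normal} we have $k=252$ and $\delta=504d$, so $\delta/r=42d$. Varying $a_{42}$ by multiples of a fixed section keeps exactly $42d$ fibres over $C$ fixed. So the constant $\delta/r$ in the argument of Proposition \ref{bend} is optimal.

Our method counts only complex moduli. It gives no bound for $h^{1,1}$, and it does not treat fourfolds without a fibration by surfaces.
\end{remark}

\end{document}
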